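\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\F{\mathbf F}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Valuations and completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of de Felipe and Teissier, a valuation centered in a local domain extends uniquely to the henselization, with the same value group. We determine how far each half of this theorem remains true for the completion $\hat R$ of a quasi-excellent local domain $R$. We characterize, by a necessary and sufficient condition on the formal fibers, the rings all of whose valuations extend to $\hat R$ with the same value group. For a given residue characteristic, dimension and value group, we find the smallest enlargement of the group which always allows an extension of the same rank. Thus Teissier's conjecture that no enlargement is needed is decided for each ring and for each group; it can fail in positive residue characteristic. Finally, we characterize the valuations whose extension is unique.
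\end{abstract}

\maketitle

\section{Introduction}

The henselization of a noetherian local ring is the first step on the way to its completion. This step is harmless for valuations, but several approaches to local uniformization need the completion itself. In this paper we locate the obstruction to going further: inseparable extensions of the base field can destroy the noetherianity of the local rings of the formal fibers.

\subsection*{Extension of valuations beyond the henselization}
Let $R$ be a local domain with maximal ideal $m$, residue field $k$ and fraction field $K$. Let $\nu$ be a valuation of $K$ centered in $R$, with ring $V$, value group $\Phi$ and residue field $k_\nu$. An \emph{extension} of $\nu$ to a local $R$-algebra $S$ consists of a prime $H$ of $S$ with $H\cap R=(0)$, called the \emph{support}, and a valuation centered in $S/H$ which extends $\nu$. It is \emph{immediate} if its value group is $\Phi$ and its residue field is $k_\nu$. De Felipe and Teissier \cite[Theorem 1]{FT} prove that $\nu$ has exactly one extension to the henselization $R^h$, that its support is a minimal prime, and that its value group is $\Phi$. Another proof is given in \cite{ALN}.

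From now on $R$ is noetherian. We call \emph{partial completion} of $R$ a noetherian local $R$-algebra $S$ such that $S/mS=k$ and $R\to S$ is regular, that is, flat with geometrically regular fibers. Then $S/m^nS=R/m^n$ for all $n$, so that $R\subseteq S\subseteq\hat R$. The henselization is always a partial completion, and so is $\hat R$ when $R$ is quasi-excellent.

We use two invariants. Writing $\rr$ for the rational rank, the first is
\[\delta(R,\nu)=\dim R-\rr\Phi-\trdeg_kk_\nu\geq0.\]
For the second, let $\Psi$ be the smallest convex subgroup of $\Phi$ such that $\Phi/\Psi$ is isomorphic to a lexicographic power $\Z^s$, $s\geq0$. For $p$ zero or prime, put
\[\Phi^{(p)}=\begin{cases}\Phi&\text{if $p=0$ or $\Psi$ has rank at most one,}\\
\Phi+\Psi[1/p]\subseteq\Phi\otimes\Q&\text{otherwise.}\end{cases}\]

\begin{mainthm}\label{T1}
Let $R$ be a noetherian local domain of residue characteristic $p\geq0$, let $S$ be a partial completion of $R$, and let $\nu$ be a valuation centered in $R$.
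\begin{enumerate}
\item There is an extension of $\nu$ to $S$ with value group contained in $\Phi^{(p)}$.
\item If $p=0$ or $\delta(R,\nu)\leq1$, there is an immediate extension of $\nu$ to $S$.
\end{enumerate}
Both statements are optimal:
\begin{enumerate}
\item[(3)] Let $k$ be any field of characteristic $p>0$, let $\Phi$ be any ordered abelian group of finite rational rank $n$ with $\Phi^{(p)}\neq\Phi$, and let $d\geq n+2$. There is a valuation centered in $k[X_1,\dots,X_d]_{(X_1,\dots,X_d)}$, with value group $\Phi$ and residue field $k$, such that the value group of every extension of the same rank to $k[[X_1,\dots,X_d]]$ contains $\Phi^{(p)}$.
\end{enumerate}
\end{mainthm}

Next we fix the ring and let the valuation vary. We write $\kappa(P)$ for the residue field at a prime $P$.

\begin{mainthm}\label{T2}
Let $R$ be a quasi-excellent local domain and $S$ a partial completion of $R$. For a prime $P$ of $R$ of height $h\geq2$, let $\Omega_P$ be an algebraically closed extension of $\kappa(P)$ of transcendence degree $h-2$. The following are equivalent:
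\begin{enumerate}
\item Every valuation centered in $R$ has an immediate extension to $S$.
\item Every valuation centered in $R$ has an extension to $S$ with the same value group.
\item For every prime $P$ of height at least two, the local rings of $S\otimes_R\Omega_P$ are noetherian.
\end{enumerate}
\end{mainthm}

The last theorem says that, for each single valuation, the three conclusions of \cite[Theorem 1]{FT} hold or fail together.

\begin{mainthm}\label{T3}
Let $R$ be a noetherian local domain, $S$ a partial completion of $R$, and $\nu$ a valuation of rank $r$ centered in $R$. Let $T$ be the localization of $S\otimes_RV$ at the maximal ideal generated by the maximal ideal of $V$. The following are equivalent:
\begin{enumerate}
\item $\nu$ has exactly one extension to $S$.
\item The support of every extension of $\nu$ to $S$ is a minimal prime.
\item Every extension of $\nu$ to $S$ has value group $\Phi$.
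\item $\dim T=r$.
\end{enumerate}
When they hold, $T$ is the valuation ring of the extension, which is immediate.
\end{mainthm}

For $S=R^h$ the fibers of $T$ over $V$ have dimension zero, so (4) holds. This is the noetherian case of \cite[Theorem 1]{FT}. We do not claim a new proof of that theorem, since we use its classical special case, that of valuation rings.

\subsection*{Motivation}
Teissier conjectured that every valuation centered in a quasi-excellent local domain has an extension to $\hat R$ with the same value group; see \cite[5.19]{T1} and the introductions of \cite{HOST} and \cite{FT}. In rank one such an extension is obtained by continuity (\cite{CG}, \cite[\S2]{HOST}). Rational Abhyankar valuations of equicharacteristic excellent rings are treated in \cite[\S7.2]{T2}. Uniqueness was studied by Heinzer and Sally \cite{HS}. Herrera Govantes, Olalla Acosta, Spivakovsky and Teissier \cite{HOST} describe all extensions, one rank at a time, by chains of prime ideals, and give conditions under which a chain determines the extension. Cutkosky \cite{C} showed that the value semigroup may have to grow. The manuscript \cite{HOST2} is also devoted to the conjecture. We have not examined its arguments and do not use it; by Theorem~\ref{T1}.(3), the conjecture cannot hold without some restriction.

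Theorem~\ref{T1} gives the exact restriction. The conjecture holds for all valuations with group $\Phi$ on all $d$-dimensional quasi-excellent local domains of residue characteristic $p$ if and only if $p=0$, or $d\leq\rr\Phi+1$, or $\Phi$ is a lexicographic product $\Z^s\times\Psi$ with $\Psi$ archimedean or $p$-divisible. In the positive cases we do not address the finer ``scalewise birational'' form of the conjecture stated in \cite{HOST}.

\subsection*{Strategy of the proof}
As in \cite{HOST}, we decompose $\nu$ into valuations of rank one. At each step, a point of a fiber of $S$ must be lifted to a valuation ring. If the local ring of the fiber is noetherian, it is regular, and we lift the point by cutting with a regular system of parameters. If the step is discrete, or if enough $p$-th roots are available, we lift it by formal smoothness.

For the converse statements we exploit an infinite algebraic extension in the residue field of a coarsening of $\nu$. The relevance of such extensions was observed in \cite{HOST}, and Cutkosky \cite{C} uses a separable one. Ours are purely inseparable. We arrange that their defining equations hold before reduction only up to errors whose values tend quickly to zero. In the completion these errors become close to $p$-th powers, and this forces new values.

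\subsection*{Applications of our method}
For $S=\hat R$ the criteria become explicit. If $k$ has characteristic $p>0$ and $[k:k^p]<\infty$, the conjecture holds for $R$ exactly when the formal fiber at each prime $P\ni p$ of height two has dimension zero and $(R/P)^h$ is already complete for each prime $P\ni p$ of greater height. It fails for \emph{every} local domain essentially of finite type over a field or over $\Z$ which has positive residue characteristic and dimension at least four. We also determine the rings for which \cite[Theorem 1]{FT} holds word for word with $\hat R$ in place of $R^h$.

\subsection*{Organization of the paper}
Section~\ref{S2} contains the existence results. The proofs of Theorems~\ref{T1} and~\ref{T2} are completed in Section~\ref{S3}. Theorem~\ref{T3} is proved in Section~\ref{S4}, and the applications are in Section~\ref{S5}.

\section{Formal fibers from a valuative viewpoint}\label{S2}

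In this section $S$ is a partial completion of $R$. Unadorned tensor products of $R$-algebras are over $R$, and $m_A$ denotes the maximal ideal of a local ring $A$.

\subsection{Preliminaries}
We shall use the following known results.
\begin{itemize}
\item[(F1)] For a valuation centered in a noetherian local domain $A$, the sum of the rational rank and the residual transcendence degree is at most $\dim A$. In case of equality the residue field extension is finitely generated \cite[Theorem 1]{A}. In an extension of valued fields, this sum increases at most by the transcendence degree \cite[Ch.~VI, \S10, no.~3]{B}.
\item[(F2)] A filtered inductive limit of noetherian local rings $A_\alpha$, along flat local maps with $m_{A_\alpha}A_\beta=m_{A_\beta}$, is noetherian \cite[$0_{\rm III}$, 10.3.1.3]{EGA}. In particular, the local rings of an ind-\'etale algebra over a noetherian (resp.\ regular) ring are noetherian (resp.\ regular).
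\item[(F3)] Let $A\to C$ be a flat local map of noetherian local rings. A sequence $z$ in $m_C$ which is regular on $C/m_AC$ is regular on $C$, and $C/(z)$ is flat over $A$ \cite[Corollary to Theorem 22.5]{M}.
\item[(F4)] Suppose moreover that $C/m_AC$ is geometrically regular over $A/m_A$. If $J$ is an ideal of square zero in an $A$-algebra $D$, every map of $A$-algebras $C\to D/J$ which kills a power of $m_C$ lifts to $D$ \cite[$0_{\rm IV}$, 19.7.1 and 22.5.8]{EGA}.
\item[(F5)] The henselization of a valuation ring is a valuation ring with the same value group and residue field \cite[Corollary 4.1]{FT}.
\item[(F6)] Any prescribed extensions of the value group and of the residue field of a valued field are realized by a valued field extension \cite[Theorem 2.14]{Ku}, which may be taken maximal. Maximality is equivalent to spherical completeness \cite[Theorem 4]{Ka}, and a maximal field is henselian and defectless \cite[\S31]{W}. Spherical completeness passes to quotients and localizations of a valuation ring at prime ideals, and implies completeness.
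\end{itemize}

\begin{lemma}\label{fib}
Let $P$ be a prime of $R$ and $L$ a field extension of $\kappa(P)$. The local rings of $S\otimes L$ are domains. They are noetherian and regular if $L$ is separable algebraic over a finitely generated extension of $\kappa(P)$. They are noetherian if those of $S\otimes L'$ are, for some field $L'\supseteq L$.
\end{lemma}
\begin{proof}
If $L$ is finitely generated, $S\otimes L$ is noetherian and regular because $R\to S$ is regular. The three assertions follow, respectively, by passage to the limit, by (F2), and by faithful flatness.
\end{proof}

\subsection{Lifting a point with noetherian local ring}

\begin{lemma}\label{step}
Let $U$ be an $R$-algebra which is a valuation ring of rank one, with fraction field $F$ and residue field $L$. Assume that $L$ has finite transcendence degree over $\kappa(P)$, where $P=\ker(R\to L)$. Let $x$ be a prime of $S\otimes L$ whose local ring $O$ is noetherian.
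\begin{enumerate}
\item There are a prime $x'$ of $S\otimes F$ and a valuation ring of $\kappa(x')$ which extends $U$, has the same value group, contains the image of $S$, and has residue field $\kappa(x)$ as an $S\otimes L$-algebra.
\item Suppose that $O$ is a field, and let $D_0$ be the local ring of $S\otimes U$ at $x$. Every element of $D_0$ outside $\bigcap_{0\neq a\in U}aD_0$ is the product of a unit and a nonzero element of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a local $R$-subalgebra $A_0$ of $U$, essentially of finite type and dominated by $U$, with residue field $L_0$ so large that $L/L_0$ is algebraic and $m_O$ is generated by elements of $S\otimes L_0$. Let $L_1$ be the separable closure of $L_0$ in $L$. Let $A$ be the inductive limit of the finite \'etale local $A_0^h$-algebras corresponding to the finite subextensions of $L_1/L_0$. There is a local map of $A_0$-algebras $A\to U^h$ inducing the inclusion $L_1\subseteq L$.

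Let $C$ be the local ring of $S\otimes A$ at the inverse image of $x$, and $\ell$ its residue field. By (F2), $A$ and $C$ are noetherian. The map $A\to C$ is flat, and $\bar C=C/m_AC$ is regular by Lemma~\ref{fib}. As $L/L_1$ is purely inseparable, $\bar C\otimes_{L_1}L$ is local, hence equal to $O$. By the choice of $L_0$ we have $m_{\bar C}O=m_O$, so that
\[\ell\otimes_{L_1}L=\kappa(x).\]
Let $B$ be the quotient of $C$ by a lift of a regular system of parameters of $\bar C$. By (F3), $B$ is flat over $A$, and $B/m_AB=\ell$. Therefore $D=B\otimes_AU^h$ is flat over $U^h$, and $\mathfrak n=m_UD$ is a maximal ideal with residue field $\kappa(x)$.

Put $N=\bigcap_{0\neq a\in U}aD$. We claim that each $f\in D\setminus N$ can be written
\begin{equation}\label{content}
f=ag,\qquad 0\neq a\in U,\quad g\in D\setminus\mathfrak n.
\end{equation}
Choose $0\neq\pi\in m_U$ with $f\notin\pi D$. Since $m_A$ is finitely generated and $U^h$ has rank one, some power $m_A^e$ maps into $\pi U^h$. The flat module $B/m_A^eB$ over the artinian local ring $A/m_A^e$ is free. Hence $D/\pi D$ is free over $U^h/\pi U^h$. Lift the nonzero coordinates of $f$ in a basis to $U^h$, and by (F5) let $a\in U$ have the least of their values. Then $\pi/a\in m_U$ and $f=ag$, where one coordinate of $g$ is a unit. This proves the claim.

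Since $D$ is torsion free over $U$, an element of the form \eqref{content} is not in $N$, and it determines the value of $a$. Let $w(f)$ be this value, and put $w=\infty$ on $N$. Then $w$ is additive on products because $\mathfrak n$ is prime. It satisfies the ultrametric inequality because the elements with $w(f)\geq w(a)$ form the ideal $aD$. So $w$ is a valuation on $D/N$, with the value group of $U$ and residue field $\kappa(x)$. Let $x'$ be the kernel of $S\otimes F\to\Frac(D/N)$. The residue field of the restriction of $w$ to $\kappa(x')$ is a subfield of $\kappa(x)$ containing the image of $S\otimes L$, so it equals $\kappa(x)$. This proves (1).

If $O$ is a field, then $B=C$, and $D_{\mathfrak n}$ is the local ring of $S\otimes U^h$ at $x$. It is faithfully flat over $D_0$. For $f\in D_0$ and $a\in U$, the relations $f\in aD_{\mathfrak n}$ and $fD_{\mathfrak n}=aD_{\mathfrak n}$ therefore descend to $D_0$, and (2) follows from \eqref{content}.
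\end{proof}

The following notation will be used throughout. Let $(0)=\p_0\subsetneq\dots\subsetneq\p_r$ be the primes of $V$, and put
\[P_i=\p_i\cap R,\qquad K_i=\Frac(V/\p_i),\qquad U_i=(V/\p_{i-1})_{\p_i}.\]
For $i\geq1$, the ring $U_i$ is a valuation ring of rank one of $K_{i-1}$ with residue field $K_i$. By (F1), $\tau_i=\trdeg_{\kappa(P_i)}K_i$ is finite.

\begin{definition}
A prime $x$ of $S\otimes K_i$ is \emph{good} if $V/\p_i$ has an immediate extension to $\kappa(x)$ whose ring dominates the image of $S$.
\end{definition}

The zero ideal of $S\otimes K_r=K_r$ is good, and a good prime of $S\otimes K_0$ provides an immediate extension of $\nu$ to $S$.

\begin{proposition}\label{descent}
Let $i\geq1$. If $S\otimes K_i$ has a good prime with noetherian local ring, then $S\otimes K_{i-1}$ has a good prime.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{step}.(1) to $U_i$ and the given prime $x$, and compose the resulting valuation of $\kappa(x')$ with the given valuation of $\kappa(x)$. The composite extends $V/\p_{i-1}$, dominates the image of $S$ and has residue field $k_\nu$. Neither of its two components enlarges the value group, so the composite does not.
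\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}.(2)]
It suffices to show that the local ring $O$ at any good prime $x$ of $S\otimes K_i$, $i\geq1$, is noetherian. For $p=0$ this follows from Lemma~\ref{fib}. In general, suppose that $O$ is not noetherian; we show that $\delta(R,\nu)\geq2$. Let $\Delta$ be the value group of $V/\p_i$. The extension $K_i/\kappa(P_i)$ is not finitely generated, so (F1) applied to $R_{P_i}$ gives
\[\rr(\Phi/\Delta)+\tau_i\leq\hgt P_i-1.\]
On the other hand, $O$ is a domain and not a field. Take a valuation of $M=\Frac O$ centered in $O$, and compose it with an extension to its residue field of the given valuation of $\kappa(x)$. The result has rational rank at least $\rr\Delta+1$, and its residue field contains $k_\nu$. Its ring dominates the image $S'$ of $S$ in $M$. We have $\dim S'\leq\dim S/P_iS=\dim R/P_i$ and $\trdeg_{\Frac S'}M\leq\tau_i$. Hence, by (F1),
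\[\rr\Delta+1+\trdeg_kk_\nu\leq\dim R/P_i+\tau_i.\]
Adding the two inequalities gives $\delta(R,\nu)\geq2$.
\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem~\ref{T2}]
Let $i\geq1$ and $h=\hgt P_i$. By (F1), either $\tau_i=h-1$ and $K_i/\kappa(P_i)$ is finitely generated, or $\tau_i\leq h-2$ and $K_i$ embeds in $\Omega_{P_i}$ over $\kappa(P_i)$. In both cases the local rings of $S\otimes K_i$ are noetherian by Lemma~\ref{fib}. Apply Proposition~\ref{descent} for $i=r,\dots,1$.
\end{proof}

\subsection{Lifting to a maximal valuation ring}

\begin{lemma}\label{smooth}
Let $U$ be an $R$-algebra which is a complete valuation ring of rank one, with residue field $L$ of characteristic $0$ or $p>0$. Assume that $U$ is discrete, or that each of its elements is a $p$-th power. Then every map of $R$-algebras $S\to L$ lifts to $U$.
\end{lemma}
\begin{proof}
Let $Q$ be the kernel of $S\to L$ and $P=Q\cap R$. Choose $0\neq\pi\in m_U$ with $PU\subseteq\pi U$, taking a uniformizer if $U$ is discrete. We claim that the map of $\kappa(P)$-algebras $U/\pi U\to L$ has a section.

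In the discrete case it is an isomorphism. In the other case we follow the usual construction of a coefficient field. Let $E$ be a maximal subfield of $U/\pi U$ containing $\kappa(P)$. It is perfect: in characteristic $p$, a $p$-th root of an element of $E\setminus E^p$ would generate a larger subfield. The extension $L/E$ is algebraic, since a lift of a transcendental element would also generate a larger subfield. Finally, $U/\pi U$ is henselian because its maximal ideal is nil. So every finite subextension of $L/E$ lifts, and $E$ maps onto $L$.

We obtain a map of $R_P$-algebras $S_Q\to U/\pi U$ which kills $Q$. Any lift of it to $U/\pi^nU$ kills $Q^n$, and therefore lifts to $U/\pi^{n+1}U$ by (F4). Pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}.(1)]
By part (2) we may assume $p>0$. If $r=0$, then $S=R$ is a field, so assume $r\geq1$. By (F6), $V$ has a maximal extension $W$ with value group $\Phi^{(p)}$ and algebraically closed residue field. Let $\q_0\subsetneq\dots\subsetneq\q_r$ be its primes. We construct maps of $R$-algebras $S\to W/\q_i$ by descending induction on $i$. For $i=r-1$ the target is complete of rank one, so the map from $R$ extends to $\hat R$ by continuity.

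Let $1\leq i\leq r-1$ and $U=(W/\q_{i-1})_{\q_i}$, which is complete of rank one. If $U$ is not discrete, then $\Psi$ has rank at least two and the value group of $W/\q_{i-1}$ is a convex subgroup of $\Psi[1/p]$. In that case $\Frac(W/\q_{i-1})$ is henselian and defectless, with $p$-divisible value group and algebraically closed residue field. It has no extension of degree $p$, so all its elements are $p$-th powers. In either case Lemma~\ref{smooth} lifts $S\to W/\q_i\subseteq U/m_U$ to $U$. The lift takes values in $W/\q_{i-1}$, which is the inverse image of $W/\q_i$ in $U$.

The resulting map $S\to W$ is local because $m_S=mS$. It defines the required extension.
\end{proof}

\section{Inseparability and the growth of the value group}\label{S3}

\subsection{End of the proof of Theorem 1}\label{sharp}

\begin{proof}[Proof of Theorem~\ref{T1}.(3)]
Since $\Phi^{(p)}\neq\Phi$, the largest proper convex subgroup $\Psi'$ of $\Psi$ is nonzero. By the minimality of $\Psi$, there is an order preserving homomorphism $\rho\colon\Psi\to\mathbf R$ with kernel $\Psi'$ and dense image. Put $q_i=p^i$, $Q_0=1$ and $Q_i=q_1\cdots q_i$. Let $(\psi_i)_{i\geq1}$ list the countable group $\Psi$, each element appearing infinitely often. As $\rho(q_i\Psi)$ is dense, we can choose
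\begin{equation}\label{gamma}
\gamma_i\in\psi_i+q_i\Psi\quad\text{such that $\rho(Q_{i-1}\gamma_i)$ decreases strictly to $0$.}
\end{equation}

\emph{A field with value group $\Phi$:}
Give $k(s_1,\dots,s_n)$ a monomial valuation $v$ whose values $v(s_j)\in\Phi$ are positive and rationally independent. Choose it so that $t=s_1$ has its value in $\Psi'$, with multiples cofinal in $\Psi'$. The group $\Phi$ is reached from $\bigoplus_j\Z v(s_j)$ by an at most countable chain of extensions of prime index. To adjoin an element $\gamma$ with $l\gamma=v(a)$, $l$ prime, adjoin a root of $X^l-a$ if $l\neq p$, and a root of $X^p+bX-a$, with $b\neq0$ and $v(b)>(p-1)\gamma$, if $l=p$. The root has value $\gamma$. By the fundamental inequality, we obtain in the limit a separable algebraic extension $(F,v)$ with value group $\Phi$ and residue field $k$.

Let $v'$ be the coarsening of $v$ with group $\Phi/\Psi'$. Its residue field $\bar F$ has finite transcendence degree over $k$ and carries a valuation $\bar v$ with group $\Psi'$ and residue field $k$. The completion $\bar F^c$ is an immediate extension of $\bar F$. It contains $k((t))$, where we still write $t$ for the residue of $t$.

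\emph{A tower of power series:}
Given $c_i\in\F_p$, put $\eta_j=\sum_{i>j}c_it^{Q_{i-1}/Q_j}\in t\F_p[[t]]$ for $j\geq0$. Then
\begin{equation}\label{eta}
\eta_{i-1}=c_it+\eta_i^{q_i}.
\end{equation}
There are uncountably many series $\eta_0$, so they include an infinite family which is algebraically independent over $\F_p$. It remains so over $k$, since $k\otimes_{\F_p}\F_p[[t]]\to k[[t]]$ is injective. We may therefore fix the $c_i$ so that $\eta_0$ is transcendental over $\bar F$. Then $[\bar F(\eta_i):\bar F(\eta_{i-1})]=q_i$.

\emph{An inexact lift of the tower:}
Extend $v'$ to $F(Y_0)$ by the Gauss valuation, and identify the residue of $Y_0$ with $\eta_0$. Choose $e_i\in F$ with $v(e_i)=\gamma_i$, and successively adjoin a root $Y_i$ of the separable polynomial
\[X^{q_i}+e_i(X+1)+c_it-Y_{i-1}.\]
Since $v'(e_i)>0$, its reduction is the minimal polynomial of $\eta_i$ over $\bar F(\eta_{i-1})$. Hence $v'$ extends to $E=F(Y_0,Y_1,\dots)$ with the same value group and with residue field $\bigcup_i\bar F(\eta_i)\subseteq\bar F^c$, the residue of $Y_i$ being $\eta_i$. Composing with $\bar v$, we extend $v$ to $E$ with value group $\Phi$ and residue field $k$. We have $v(Y_i)\geq v(t)$ and, with $\epsilon_i=e_i(1+Y_i)$,
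\begin{equation}\label{Y}
Y_{i-1}=c_it+Y_i^{q_i}+\epsilon_i,\qquad v(\epsilon_i)=\gamma_i.
\end{equation}

\emph{Passage to a finitely generated field:}
We place $E$ inside the henselization of a function field, following an idea of Kuhlmann \cite[Theorem 1.3]{Ku}. The field $E$ is separable algebraic over $E_0=k(s_1,\dots,s_n,Y_0)$, generated by nonzero elements $\theta_1,\theta_2,\dots$. Extend $v$ to an algebraic closure of the completion $E^c$, and take henselizations there. Put $z_0=0$ and $z_j=z_{j-1}+b_j\theta_j$, with $b_j\in E_0^*$ chosen so that:
\begin{itemize}
\item $E_0(z_j)=E_0(\theta_1,\dots,\theta_j)$, which excludes only finitely many $b_j$;
\item the values $v(b_j\theta_j)$ are positive, strictly increasing and cofinal in $\Phi$;
\item $v(b_j\theta_j)>v(z_{j-1}-\zeta)$ for each conjugate $\zeta\neq z_{j-1}$ of $z_{j-1}$ over $E_0$.
\end{itemize}
Let $z=\lim z_j\in E^c$. A conjugate $\zeta$ of $z_j$ over $E_0(z)^h$ satisfies $v(z-\zeta)=v(z-z_j)=v(b_{j+1}\theta_{j+1})$, so $\zeta=z_j$ by the last condition. By separability, $E\subseteq E_0(z)^h$.

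The field $E^c$ contains a field of Laurent series over $k$, so it has infinite transcendence degree. Choose in it a family $z'$ of $d-n-2$ elements of positive value, algebraically independent over $E_0(z)$. Let $R$ be the localization of $k[s_1,\dots,s_n,Y_0,z,z']$ at the ideal generated by these $d$ elements, and let $\nu$ be the restriction of $v$ to $K=\Frac R$. Since $K\subseteq E^c$ and $E\subseteq K^h$, the valuation $\nu$ has value group $\Phi$ and residue field $k$.

\emph{The values forced by the completion:}
Let $\mu$ be an extension of $\nu$ to $\hat R$, with support $H$ and value group $\hat\Phi$ of the same rank as $\Phi$. The convex subgroups of $\hat\Phi$ are then the convex hulls of those of $\Phi$. In particular, if $\hat\Psi$ and $\hat\Psi'$ are the hulls of $\Psi$ and $\Psi'$, the group $\hat\Psi/\hat\Psi'$ is archimedean.

The henselization of $\Frac(\hat R/H)$ has value group $\hat\Phi$. It contains $K^h$, hence the $Y_i$. It also contains the images of the series $\eta_i\in t\hat R$. In this field put $\xi_i=Y_i-\eta_i$, so that $\mu(\xi_i)\geq v(t)$. By \eqref{eta} and \eqref{Y} we have $\xi_{i-1}=\xi_i^{q_i}+\epsilon_i$, whence
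\begin{equation}\label{key}
\xi_0=\xi_i^{Q_i}+\sigma_i,\qquad\sigma_i=\sum_{j=1}^i\epsilon_j^{Q_{j-1}}.
\end{equation}
By \eqref{gamma}, $\mu(\sigma_i)=Q_{i-1}\gamma_i$, which exceeds every element of $\hat\Psi'$. So \eqref{key} gives $\mu(\xi_0)\geq Q_iv(t)$ for all $i$. Thus $\mu(\xi_0)$, possibly infinite, exceeds every element of $\hat\Psi'$. As $\hat\Psi/\hat\Psi'$ is archimedean, \eqref{gamma} now implies $\mu(\xi_0)>\mu(\sigma_i)$ for large $i$. For those $i$, \eqref{key} yields $Q_i\mu(\xi_i)=Q_{i-1}\gamma_i$, that is, $\gamma_i=q_i\mu(\xi_i)$. Hence $\psi_i\in p^i\hat\Phi$ for all large $i$. Each element of $\Psi$ is therefore divisible in $\hat\Phi$ by all powers of $p$, and $\Phi^{(p)}\subseteq\hat\Phi$.

It remains to see that $z$ is transcendental over $E_0$. Take $d=n+2$. We have shown that $\nu$ has no immediate extension to $\hat R$, so $\dim R\geq n+2$ by Theorem~\ref{T1}.(2). Thus $z$ is transcendental, and for every $d$ our generators of $R$ are algebraically independent.
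\end{proof}

\subsection{End of the proof of Theorem 2}
We now have to produce a similar valuation on a prescribed ring.

\begin{lemma}\label{surface}
Let $R$ be quasi-excellent and $P$ a prime of height $h\geq1$. There is a discrete valuation ring of $K$ which dominates $R_P$, with residual transcendence degree $h-1$. If $h\geq2$, there is a two-dimensional regular local ring with fraction field $K$ which dominates $R_P$ and whose residue field is finitely generated of transcendence degree $h-2$ over $\kappa(P)$.
\end{lemma}
\begin{proof}
Let $b_1,\dots,b_h$ be a system of parameters of $R_P$ and $R'=R_P[b_2/b_1,\dots,b_h/b_1]$. By analytic independence \cite[Theorem 14.5]{M}, $R'/PR'$ is a polynomial ring in $h-1$ variables over $\kappa(P)$. The prime $PR'$ is the radical of $b_1R'$, so it has height one. The normalization $R''$ is finite over $R'$. Let $\q$ be a prime of $R''$ over $PR'$. Then $R''_\q$ is the first ring required. Choose $f\notin\q$ such that $\q R''_f$ is principal and $(R''/\q)_f$ is regular. If $h\geq2$, the localization of $R''_f$ at the inverse image of a height one prime of $(R''/\q)_f$ is the second.
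\end{proof}

\begin{lemma}\label{tower}
Let $A_0$ be a two-dimensional regular local ring with fraction field $K$ and residue field $k_0$ of characteristic $p>0$. Let $k_{i+1}=k_i(a_i^{1/p})$, with $a_i\in k_i\setminus k_i^p$, be an infinite tower, and put $q=p+1$. There are two-dimensional regular local rings $A_i\subset K$, each dominating the preceding one, with residue fields $k_i$ and regular parameters $(u_i,w_i)$, such that:
\begin{enumerate}
\item $u_{i+1}=\alpha_i^p-\tilde a_i$, where $\tilde a_i\in A_i$ lifts $a_i$ and $\alpha_i\in A_{i+1}$ lifts $a_i^{1/p}$.
\item $U=\bigcup_iA_i$ is the ring of a valuation $v$ with group $\Z[1/q]$, and $v(u_i)=v(w_i)=q^{-i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $A_i$, choose $\tilde a_i$ and put $\alpha_i=w_i/u_i$ and $u_{i+1}=\alpha_i^p-\tilde a_i$. The quadratic transform $A'_i=A_i[\alpha_i]_{(u_i,u_{i+1})}$ is regular of dimension two, with residue field $k_{i+1}$. Make $p$ further quadratic transforms, with parameters $(u_{i+1},u_i/u_{i+1}^j)$ for $j=1,\dots,p$. Call the last one $A_{i+1}$, and put $w_{i+1}=u_i/u_{i+1}^p$. In $U$ the $\alpha_i$ are units, and $u_i=\alpha_{i+1}u_{i+1}^q$.

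Let $0\neq f\in A_i$ have order $e$. The image of $f/u_i^e$ in the polynomial ring $A_i[\alpha_i]/(u_i)$ over $k_i$ is nonzero of degree at most $e$, so $f/u_i^e$ has order at most $e/p$ in $A'_i$. For the same reason, the order of the strict transform does not increase in the next $p$ steps. After finitely many steps the strict transform is a unit. Hence each nonzero element of $U$ is a unit times a power of some $u_j$, which gives (2).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T2}]
Only $(2)\Rightarrow(3)$ remains. Suppose that the local ring of $S\otimes\Omega_P$ at a prime $x$ is not noetherian. Then $P\neq m$. Let $A_0$ be the two-dimensional ring of Lemma~\ref{surface}, and identify $\Omega_P$, over $\kappa(P)$, with an algebraic closure of its residue field $k_0$. By Lemma~\ref{fib}, $k_0$ has characteristic $p>0$.

\emph{Choice of the tower:}
For $k_0\subseteq F\subseteq\Omega_P$, let $O_F$ be the local ring of $S\otimes F$ at the prime below $x$. Each finite extension $F$ of $k_0$ has a finite purely inseparable extension $F'$ with $m_{O_F}O_{F'}\neq m_{O_{F'}}$. Indeed, if equality held for all such $F'$, it would hold for their finite separable extensions. These are cofinal among the finite extensions of $F$, so $O_{\Omega_P}$ would be noetherian by (F2).

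Iterating and refining, we obtain a tower $k_{i+1}=k_i(a_i^{1/p})$ as in Lemma~\ref{tower} such that, with $O_i=O_{k_i}$, we have $m_{O_i}O_{i+1}\neq m_{O_{i+1}}$ for infinitely many $i$. Call these indices \emph{ramified}. Note that $O_{i+1}=O_i[X]/(X^p-a_i)$. If $i$ is ramified, $X^p-a_i$ is reducible modulo $m_{O_i}$. So there is $b_i\in O_i$ with
\begin{equation}\label{ram}
b_i^p-a_i\in m_{O_i},\qquad m_{O_{i+1}}=(m_{O_i},\,a_i^{1/p}-b_i).
\end{equation}

\emph{Choice of the valuation:}
Let $U$ be given by Lemma~\ref{tower}. Its residue field is $L=\bigcup_ik_i$. Let $y$ be the prime of $S\otimes L$ below $x$. The image of $S$ in $\kappa(y)$ is a noetherian local domain which is not a field, so it is dominated by a discrete valuation ring of its fraction field. Extend this valuation to a valuation of rank one of $\kappa(y)$. Its restriction $\bar\nu$ to $L$ has rank one, and its ring dominates $R/P$. Let $\nu$ be the composite of $v$ and $\bar\nu$. It has rank two and is centered in $R$.

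Suppose that $\nu$ has an extension to $S$ with the same value group. This extension is composed of a valuation with group $\Z[1/q]$, still denoted by $v$, whose ring $W$ dominates $U$, and of a valuation of rank one of $M=W/m_W$ extending $\bar\nu$.

We claim that the kernel of $S\otimes L\to M$ is $y$. Consider $f=\sum_js_j\otimes c_j$, and choose $r_{j,n}\in R$ with $s_j-r_{j,n}\in m^nS$. Both $M$ and $\kappa(y)$ are valued extensions of rank one of $L$ in which $S$ has nonnegative values. In both, the image of $f$ is therefore the limit of the sequence $\sum_jr_{j,n}c_j$ of elements of $L$. So it vanishes in one if and only if it vanishes in the other.

\emph{The contradiction:}
Let $C_i$ be the local ring of $S\otimes A_i$ at the inverse image of $y$. By the claim we have local maps $C_i\to C_{i+1}\to W$. Since $C_i/(u_i,w_i)=O_i$ is noetherian, $m_{C_i}$ is finitely generated. Let $\lambda_i>0$ be the least value of $v$ on it.

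If $i$ is not ramified, $m_{C_{i+1}}$ is generated by $m_{C_i}$, $u_{i+1}$ and $w_{i+1}$. If $i$ is ramified, lift $b_i$ to $\tilde b_i\in C_i$. By \eqref{ram}, only one more generator $\alpha_i-\tilde b_i$ is needed. Since $p\in m_{C_i}$, it satisfies
\begin{equation}\label{cong}
(\alpha_i-\tilde b_i)^p\equiv\alpha_i^p-\tilde a_i=u_{i+1}\pmod{m_{C_i}C_{i+1}}.
\end{equation}
In both cases $p\lambda_{i+1}\geq\min(\lambda_i,q^{-i-1})$. Thus the positive numbers $d_i=q^{i+1}\lambda_i$ satisfy
\[d_{i+1}\geq\frac qp\min(d_i,1).\]
As $q>p$, we have $d_i>1$ for all large $i$, that is, $\lambda_i>v(u_{i+1})$. For a large ramified $i$, \eqref{cong} then gives $p\,v(\alpha_i-\tilde b_i)=q^{-i-1}$. This is impossible in $\Z[1/q]$.
\end{proof}

\section{Uniqueness of the extension}\label{S4}

Let $T$ be as in Theorem~\ref{T3}. It is faithfully flat over $V$, and $T/\p_rT=k_\nu$. The ring $T\otimes_VK$ is a localization of $S$. If $W$ is the ring of an extension of $\nu$, the map $S\otimes V\to W$ induces a local map $T\to W$. It follows that the extensions of $\nu$ correspond to the pairs formed by a prime $y$ of $T$ over $(0)\subset V$ and a valuation centered in $T/y$. The support is minimal if and only if $y$ is. By flatness, all minimal primes of $T$ lie over $(0)$.

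\begin{lemma}\label{dim}
A prime of $T$ over $\p_{i-1}$ is contained in a prime over $\p_i$. If all the fibers $T\otimes_VK_i$ have dimension zero, then $\dim T=r$. Otherwise $\dim T>r$.
\end{lemma}
\begin{proof}
If $y$ lies over $\p_{i-1}$, then $T/y$ is torsion free over $V/\p_{i-1}$ and dominates it, so it is faithfully flat. This gives the first assertion, and the second follows. A strict inclusion of primes over $\p_i$ can be continued $r-i$ steps upwards by the first assertion, and $i$ steps downwards by flatness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Assume (4). We show by descending induction on $i$ that every element of $T/\p_iT$ is the product of a unit and an element of $V$. This is clear for $i=r$. Suppose that it holds for some $i\geq1$. Then $\p_iT$ is the only prime of $T$ over $\p_i$. By Lemma~\ref{dim}, the ring $D_0=T\otimes_VU_i$ is local, so it is of the form considered in Lemma~\ref{step}.(2).

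Put $N_0=\bigcap_{0\neq a\in U_i}aD_0$. By faithful flatness $N_0\cap U_i=(0)$, and by Lemma~\ref{step}.(2) all elements outside $N_0$ become units in $T\otimes_VK_{i-1}$. So this fiber is local, with maximal ideal generated by $N_0$. It has dimension zero, and it is a domain by Lemma~\ref{fib}. Hence $N_0=0$.

A nonzero element $f$ of $T/\p_{i-1}T$ is therefore of the form $cg$, with $c\in K_{i-1}^*$ and $g\in T/\p_{i-1}T$ nonzero modulo $\p_i$. By induction $g\equiv au$ modulo $\p_iT$, with $a\in V\setminus\p_i$ and $u$ a unit. Since $\p_i=a\p_i$, we get $g=au'$ with $u'$ a unit. Thus $f=cau'$, and $ca\in V/\p_{i-1}$ by faithful flatness. This completes the induction.

The case $i=0$ shows that $T$ is a valuation ring which is an immediate extension of $V$. Its only prime over $(0)$ is $(0)$, and the only valuation ring of $\Frac T$ dominating it is $T$. This proves (1), (2), (3) and the final assertion.

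Now assume that (4) fails. There is a chain of primes of length $r+1$ from a minimal prime $y$ of $T$ to $m_T$. Some valuation ring dominating $T/y$ has a chain of primes lying over it. This gives an extension with minimal support and rank greater than $r$, so (3) fails.

To show that (1) and (2) fail, it suffices to find an extension whose support is not minimal. By Lemma~\ref{dim}, some prime $x$ of $T$ over some $\p_i$ is not minimal in its fiber. Choose $z\in xT_x$ nonzero modulo $\p_iT_x$. Let $A$ range over the local $R$-subalgebras of $V_{\p_i}$ which are essentially of finite type and dominated by it. Then $T_x$ is the inductive limit of the local rings $C_A$ of $S\otimes A$ at the primes below $x$. For large $A$, the element $z$ lies in $m_{C_A}$ and is nonzero in $C_A/m_AC_A$, which is a domain by Lemma~\ref{fib}. By (F3) and passage to the limit, $z$ is not a zero divisor in $T_x$, and $T_x/zT_x$ is flat over $V$. A minimal prime of $zT_x$ therefore lies over $(0)\subset V$ and is not a minimal prime of $T_x$. It defines the required support.
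\end{proof}

\section{Applications}\label{S5}

In this section $R$ is a quasi-excellent local domain and $S=\hat R$.

\begin{lemma}\label{zero}
Let $P$ be a prime of $R$ and $L$ a field extension of $\kappa(P)$. If $L/\kappa(P)$ is algebraic, then $\hat R\otimes L$ has the same dimension as the formal fiber at $P$. Otherwise, it has dimension zero if and only if $(R/P)^h$ is complete.
\end{lemma}
\begin{proof}
The first assertion holds by integrality. If $(R/P)^h$ is complete, the formal fiber is algebraic over $\kappa(P)$, so $\hat R\otimes L$ is integral over $L$.

Conversely, let $L/\kappa(P)$ be transcendental and $\dim\hat R\otimes L=0$. Every residue field $L'$ of the formal fiber is algebraic over $\kappa(P)$. Indeed, otherwise $L'\otimes_{\kappa(P)}L$ would be faithfully flat over $\kappa(P)(X)\otimes_{\kappa(P)}\kappa(P)(Y)$, which has dimension one. The reduced ring $\widehat{R/P}$ embeds in a finite product of such fields $L'$. So each of its elements $f$ is a root of a nonzero polynomial over $R/P$, and this polynomial has finitely many roots in $\widehat{R/P}$. By Artin approximation, which holds for the quasi-excellent henselian ring $(R/P)^h$ by \cite{P}, $f$ is a limit of roots lying in $(R/P)^h$. Hence $f\in(R/P)^h$.
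\end{proof}

\subsection{The rings which satisfy Teissier's conjecture}
We say that $R$ \emph{satisfies the conjecture} if condition (2) of Theorem~\ref{T2} holds for $\hat R$.

\begin{corollary}
Assume that $k$ has characteristic $p>0$ and $[k:k^p]<\infty$. Then $R$ satisfies the conjecture if and only if, for every prime $P$ containing $p$:
\begin{enumerate}
\item if $\hgt P=2$, the formal fiber at $P$ has dimension zero;
\item if $\hgt P\geq3$, the ring $(R/P)^h$ is complete.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma~\ref{fib}, the primes not containing $p$ impose no condition in Theorem~\ref{T2}.(3). Let $p\in P$ and $A=R/P$. By the complete form of Nakayama's lemma \cite[Theorem 8.4]{M}, $\hat A$ is generated as a module over its subring of $p$-th powers by finitely many elements of $A$. Hence every element of $\hat R\otimes\Omega_P$ is a $p$-th power, and the maximal ideal of each of its local rings equals its own square. Such a local ring is noetherian if and only if it is a field. As these rings are domains, the condition at $P$ is that $\hat R\otimes\Omega_P$ have dimension zero. Apply Lemma~\ref{zero}.
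\end{proof}

\begin{corollary}
A local domain essentially of finite type over a field or over $\Z$ satisfies the conjecture if and only if it has residue characteristic zero or dimension at most three.
\end{corollary}
\begin{proof}
If $\dim R\leq3$, then $\nu$ has rank at most one or $\delta(R,\nu)\leq1$. So the conditions are sufficient by Theorem~\ref{T1}.

Let $p>0$ and $\dim R\geq4$. Choose a prime $P\ni p$ with $\dim R/P=1$; its height is at least three. The ring $R/P$ contains a field $k'$ over which $\kappa(P)$ is finitely generated. Take $0\neq t\in m/P$ and a residue field $L'$ of the formal fiber at $P$, so that $k'[[t]]\subseteq L'$. As in Subsection~\ref{sharp}, there are series $\eta_i\in\F_p[[t]]$ satisfying \eqref{eta} with $\eta_0\in L'$ transcendental over $\kappa(P)$. The field $L=\bigcup_i\kappa(P)(\eta_i)\subseteq L'$ has transcendence degree one over $\kappa(P)$, so it embeds in $\Omega_P$.

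Let $x$ be the kernel of $\hat R\otimes L\to L'$. The elements $\xi_i=\eta_i\otimes1-1\otimes\eta_i$ lie in $x$ and satisfy $\xi_0=\xi_i^{Q_i}$. Moreover, $\xi_0$ is not a zero divisor, being the image of $\eta_0-Y$ under the flat map $(\hat R\otimes\kappa(P))[Y]\to\hat R\otimes L$ which sends $Y$ to $1\otimes\eta_0$. By Krull's intersection theorem, the local ring at $x$ is not noetherian. We conclude by Lemma~\ref{fib} and Theorem~\ref{T2}.
\end{proof}

\subsection{Unique extensions to the completion}

\begin{corollary}
If $\delta(R,\nu)=0$, then $\nu$ has exactly one extension to $\hat R$. It is immediate and its support is a minimal prime.
\end{corollary}
\begin{proof}
By (F1), the support $H$ of any extension satisfies $\dim\hat R/H\geq\dim R$, so it is minimal. Apply Theorem~\ref{T3}.
\end{proof}

\begin{corollary}
Every valuation centered in $R$ has exactly one extension to $\hat R$ if and only if all the formal fibers of $R$ have dimension zero and $(R/P)^h$ is complete for every prime $P$ of height at least two.
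\end{corollary}
\begin{proof}
By (F1), $K_i/\kappa(P_i)$ is algebraic when $\hgt P_i\leq1$. So the conditions are sufficient by Lemmas~\ref{zero} and~\ref{dim} and Theorem~\ref{T3}.

Conversely, assume uniqueness for all valuations. Given $P$, let $U$ be the discrete valuation ring of Lemma~\ref{surface}, or $K$ if $P=(0)$, and let $L$ be its residue field. Let $x$ be a prime of $\hat R\otimes L$. Choose a valuation ring $\bar W$ of $\kappa(x)$ dominating the image of $\hat R$, and let $V$ be the inverse image of $\bar W\cap L$ in $U$. This valuation ring dominates $R$, and $\hat R\otimes V\to\bar W$ factors through $T$. Thus $x$ is a point of a fiber of $T$, and it is minimal by Theorem~\ref{T3} and Lemma~\ref{dim}. Hence $\dim\hat R\otimes L=0$, and Lemma~\ref{zero} gives the conditions.
\end{proof}

\begin{thebibliography}{HOST2}
\bibitem[A]{A} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956), 321--348.
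\bibitem[ALN]{ALN} M. E. Alonso Garc\'{\i}a, H. Lombardi and S. Neuwirth, \emph{On a theorem by de Felipe and Teissier about the comparison of two henselisations in the non-Noetherian case}, J. Algebra 570 (2021), 587--594.
\bibitem[B]{B} N. Bourbaki, \emph{Alg\`ebre commutative}, Chapitres 5 et 6, Hermann, 1964.
\bibitem[C]{C} S. D. Cutkosky, \emph{Extensions of valuations to the Henselization and completion}, arXiv:1712.08562.
\bibitem[CG]{CG} S. D. Cutkosky and L. Ghezzi, \emph{Completions of valuation rings}, Contemp. Math. 386 (2005), 13--34.
\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} III and IV, Publ. Math. IH\'ES 11 (1961) and 20 (1964).
\bibitem[FT]{FT} A. B. de Felipe and B. Teissier, \emph{Valuations and henselization}, arXiv:1903.10793.
\bibitem[HS]{HS} W. Heinzer and J. Sally, \emph{Extensions of valuations to the completion of a local domain}, J. Pure Appl. Algebra 71 (1991), 175--185.
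\bibitem[HOST]{HOST} F. J. Herrera Govantes, M. A. Olalla Acosta, M. Spivakovsky and B. Teissier, \emph{Extending a valuation centred in a local domain to the formal completion}, Proc. London Math. Soc. (3) 105 (2012), 571--621.
\bibitem[HOST2]{HOST2} F. J. Herrera Govantes, M. A. Olalla Acosta, M. Spivakovsky and B. Teissier, \emph{Extending valuations of local domains to complete local domains without changing the value group}, manuscript on B. Teissier's web page.
\bibitem[Ka]{Ka} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. 9 (1942), 303--321.
\bibitem[Ku]{Ku} F.-V. Kuhlmann, \emph{Value groups, residue fields and bad places of rational function fields}, Trans. Amer. Math. Soc. 356 (2004), 4559--4600.
\bibitem[M]{M} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.
\bibitem[P]{P} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986), 85--115.
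\bibitem[T1]{T1} B. Teissier, \emph{Valuations, deformations, and toric geometry}, Fields Inst. Commun. 33 (2003), 361--459.
\bibitem[T2]{T2} B. Teissier, \emph{Overweight deformations of affine toric varieties and local uniformization}, arXiv:1401.5204.
\bibitem[W]{W} S. Warner, \emph{Topological fields}, North-Holland Mathematics Studies 157, 1989.
\end{thebibliography}
\end{document}
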